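\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\fB}{\mathfrak B}
\newcommand{\bH}{\mathbf H}
\newcommand{\bU}{\mathbf U}
\newcommand{\bW}{\mathbf W}
\newcommand{\bR}{\mathbf R}
\newcommand{\bP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Pc}{P_{\mathrm c}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
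\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Dispersive Analysis of Multichannel $N$-Body Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove sharp $L^1\to L^\infty$ decay estimates for $N$-body Schr\"odinger operators whose subsystems have bound states. The particles move in $\R^d$, $d\ge3$, their number is arbitrary, and the potentials are Schwartz functions of any size and sign. In each asymptotic region of configuration space, the solution decays at the rate of the slowest scattering channel that can reach the region. There is no energy cutoff. The only spectral hypothesis is regularity of the thresholds, and we show that it holds for almost every choice of the pair coupling constants.
\end{abstract}

\section{Introduction}

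The subject of this paper is the pointwise decay of $e^{-itH}f$ for the Hamiltonian
\begin{equation}\label{eq:particles}
H=-\sum_{i=1}^N\frac1{2m_i}\triangle_{x_i}+\sum_{i<j}V_{ij}(x_i-x_j),\qquad x_i\in\R^d,\quad d\ge3 .
\end{equation}
We remove the center of mass, so that configuration space has dimension $D=d(N-1)$. Without interactions,
\begin{equation}\label{eq:free}
\|e^{-itH}f\|_{L^\infty}\les|t|^{-D/2}\|f\|_{L^1}.
\end{equation}
For $N=2$, Journ\'e, Soffer and Sogge \cite{JSS} showed that \eqref{eq:free} remains true on the continuous spectral subspace if zero is neither an eigenvalue nor a resonance. See also Yajima \cite{Ya} and Beceanu and Goldberg \cite{BG}.

For $N\ge3$ the system can break up into bound fragments. The simplest model of this phenomenon is the charge transfer model, in which heavy particles follow prescribed straight lines and a single light particle is quantized. Rodnianski, Schlag and Soffer \cite{RSS} proved that its solutions decay at the free rate if they are asymptotically orthogonal to the traveling bound states. Their results were refined in \cite{Ca}, \cite{Ch}, \cite{DSY}. In that model the bound channels form a finite dimensional space, which is removed by a condition on the data. For \eqref{eq:particles} each channel is infinite dimensional and disperses at its own rate, and collisions turn one channel into another.

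The $L^2$ theory of \eqref{eq:particles} is highly developed. Asymptotic completeness for short range potentials was proved by Sigal and Soffer \cite{SS}, see also Graf \cite{Gr}. Weighted resolvent and propagation estimates are known away from the thresholds \cite{Mo}, \cite{PSS}, \cite{Sk}, and Skibsted and Wang \cite{SW} have analyzed two-cluster thresholds. The older approach of Faddeev \cite{Fa} and Ginibre and Moulin \cite{GM} was carried to four particles with generic couplings by Hagedorn \cite{Ha}. Closest in spirit to the present paper is the work of Hagedorn and Perry \cite{HP}, who used channel dependent decay rates in regions of configuration space to prove completeness for generic systems of three and four particles. On the $L^p$ side, Hong \cite{Ho} obtained Strichartz estimates for small pair potentials, which cannot bind. The removal of smallness is raised as a problem in \cite{Zh}. We are not aware of a global $L^1\to L^\infty$ estimate for any fully interacting system of three or more particles with a bound subsystem.

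\medskip
We prove such estimates for every $N$. Let $\Pc$ project onto the continuous subspace of $H$, and let $K\ge2$ be the least number of bound fragments into which the system can split. A single particle counts as a fragment. If the thresholds are regular, then
\[
\|e^{-itH}\Pc\|_{L^1\to L^\infty}\asymp|t|^{-d(K-1)/2},\qquad|t|\ge1 .
\]
The decay is faster wherever the particles are separated. For instance, for three particles in $\R^3$ with at least one bound pair,
\[
|e^{-itH}\Pc f(x)|\les|t|^{-3/2}\,\min\Big(|t|,\;1+\min_{i<j}|x_i-x_j|\Big)^{-3/2}\|f\|_{L^1},\qquad|t|\ge1.
\]
Thus the free rate $|t|^{-3}$ holds in the free region, with no orthogonality condition relative to the bound pairs. The general statement is Theorem~\ref{thm:main}. By Theorem~\ref{thm:generic}, its hypothesis is satisfied for almost all values of the pair coupling constants. As an application we show that the distorted plane waves of every channel are uniformly bounded.

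The proof has three parts. First, we measure functions by expanding them into Gaussians with convex wave fronts. This class is preserved by free motion and by collisions. In the resulting norm, an interaction between two clusters is always followed by an integrable decay in time, whether or not the clusters are bound. The formulas for Gaussians are classical \cite{Fo}, and the convexity condition is borrowed from the theory of dispersing billiards \cite{Si}.

Second, we lift $H$ to a matrix operator indexed by chains of cluster decompositions. This is a form of Yakubovsky's equations \cite{Yak}, which we express through the action of a lattice on its flags, as in Brown \cite{Br}. We add finite rank terms that decouple the bound states of all subsystems, including embedded ones. The matrix Duhamel formula is then inverted by an operator valued Wiener theorem, a method brought to dispersive estimates by Beceanu \cite{Be} and by Beceanu and Goldberg \cite{BG}.

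Third, as in \cite{RSS}, we compare the evolution in each region with that of the corresponding cluster Hamiltonian. The argument for generic couplings uses a fractional moment bound in the manner of Aizenman and Molchanov \cite{AM}.

\section{The $N$-body model}

We use the standard geometric formulation, see \cite{HS}. Let $X$ be a Euclidean space of dimension $D>0$, and let $\cL$ be a finite family of subspaces that contains $0$ and $X$ and is closed under sums. We assume that
\begin{equation}\label{eq:gap}
\dim b-\dim a\ge3\qquad\text{whenever } a,b\in\cL,\ a\subsetneq b .
\end{equation}
For $a\in\cL$ write $X^a=a$ and $X_a=a^\perp$. The orthogonal projections onto these spaces are $\Pi^a$ and $\Pi_a$, and $x^a=\Pi^ax$. The Laplacian of $X_a$ is $\triangle_a$.

\begin{defi}
An \emph{$N$-body Hamiltonian} is an operator on $L^2(X)$ of the form
\[
H=H_0+\sum_{0\ne c\in\cL}V_c(x^c),\qquad H_0=-\tfrac12\triangle,
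\]
with real Schwartz functions $V_c\in\cS(X^c)$. For $a\in\cL$ set
\[
I_a=\sum_{c\not\subset a}V_c,\qquad H_a=H-I_a=H^a-\tfrac12\triangle_a .
\]
The \emph{subsystem} $H^a$ acts on $L^2(X^a)$, and $H^0=0$ on $\C$. The eigenvalues of the operators $H^a$, $a\ne X$, are the \emph{thresholds} of $H$.
\end{defi}

For \eqref{eq:particles}, $X$ is the space $\{\sum m_ix_i=0\}$ with the metric $\sum m_i|x_i|^2$. The elements $a$ correspond to the partitions of the particles into clusters: $X^a$ consists of the configurations in which each cluster has its center of mass at the origin. If there are $K$ clusters, then $\dim X_a=d(K-1)$. Hence \eqref{eq:gap} means $d\ge3$.

Let $P^a$ be the projection onto the pure point subspace of $H^a$. Put $P=P^X$ and $\Pc=1-P$.

\begin{defi}\label{def:adm}
We call $H$ \emph{regular} if
\begin{enumerate}
\item the range of $P$ is a finite dimensional subspace of $\cS(X)$;
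\item each threshold has a complex neighborhood in which $\la(H-z)^{-1}\Pc g,g'\ra$, $z\notin\R$, is bounded for every pair $g,g'\in C_c^\infty(X)$.
\end{enumerate}
We call $H$ \emph{admissible} if $H^a$ is regular for every $a\ne0$, including $a=X$.
\end{defi}

A subspace $b\ne X$ is a \emph{channel} if $H^b$ has an eigenvalue. In particular $b=0$ is a channel, the free one. For $a\ne X$ define
\[
n_a=\min\{\dim X_b:\ b\subset a\text{ is a channel}\},\qquad n=\min_{a\ne X}n_a,\qquad\rho_a(x)=\min_{c\not\subset a}|x^c| .
\]
Then $n\ge3$, $n_a\ge\dim X_a$ and $n_0=D$. For particles, $\rho_a(x)$ is comparable to the least distance between two particles in different clusters of $a$.

\begin{theorem}\label{thm:main}
Let $H$ be admissible. For $0<|t|\le1$ one has $\|e^{-itH}\Pc\|_{L^1\to L^\infty}\les|t|^{-D/2}$. For $|t|\ge1$ and every $a\ne X$,
\begin{equation}\label{eq:main}
|e^{-itH}\Pc f(x)|\les|t|^{-n/2}\,\min\big(|t|,\la\rho_a(x)\ra\big)^{-(n_a-n)/2}\,\|f\|_{L^1}.
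\end{equation}
The exponents $n$ and $n_a$ are exact: for $|t|\ge1$ and each fixed $\delta>0$,
\begin{equation}\label{eq:sharp}
\|e^{-itH}\Pc\|_{L^1\to L^\infty}\asymp|t|^{-n/2},\qquad
\big\|1_{\{\rho_a\ge\delta|t|\}}\,e^{-itH}\Pc\big\|_{L^1\to L^\infty}\asymp|t|^{-n_a/2}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:generic}
Let $H$ be any $N$-body Hamiltonian. Let $\mathcal C\subset\cL\setminus\{0\}$ be such that every nonzero element of $\cL$ is a sum of elements of $\mathcal C$. For $c\in\mathcal C$ let $\phi_c\in\cS(X^c)$ be strictly positive. Then
\[
H(\kappa)=H+\sum_{c\in\mathcal C}\kappa_c\,\phi_c(x^c)
\]
is admissible for Lebesgue almost every $\kappa\in\R^{\mathcal C}$.
\end{theorem}

For particles one takes $\mathcal C$ to be the set of pairs. Thus Theorem~\ref{thm:main} holds for the pair potentials $V_{ij}+\kappa_{ij}\phi_{ij}$, for any masses, any real Schwartz $V_{ij}$, and almost all $(\kappa_{ij})$.

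\begin{remark}
Embedded eigenvalues are allowed, in $H$ and in its subsystems. Condition 2 of Definition~\ref{def:adm} is necessary, since it follows from \eqref{eq:main} by taking the Laplace transform. We do not claim that \eqref{eq:main} is optimal for $1\ll\rho_a(x)\ll|t|$. The couplings in Theorem~\ref{thm:generic} vary independently, so that theorem makes no assertion about the diagonal on which all of them are equal.
\end{remark}

We write $U(t)=e^{-itH}$, $U_a(t)=e^{-itH_a}$ and $p=-i\nabla$. Inner products are linear in the first argument. By complex conjugation it is enough to consider $t\ge0$.

\section{Proof of the decay estimates}

\subsection{Bound states}

We use the following results of Perry, Sigal and Simon \cite{PSS} and Froese and Herbst \cite{FH}, see also \cite{HS}. The set of thresholds is closed, and $H$ has no positive eigenvalues. Eigenvalues that are not thresholds have finite multiplicity and can accumulate only at thresholds. Their eigenfunctions decay exponentially, and so belong to $\cS$ by elliptic regularity. Finally, let $\mathcal A$ be the generator of dilations. If $\lambda$ is not a threshold, there is $\theta>0$ such that
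\[
\chi(H)\,i[H,\mathcal A]\,\chi(H)\ge\theta\chi(H)^2+\text{compact}
\]
for real $\chi\in C_c^\infty$ supported near $\lambda$. This is the Mourre estimate.

\begin{lemma}\label{lem:spec}
{\rm(a)} If condition 2 of Definition~\ref{def:adm} holds without the factor $\Pc$, then $H$ is regular.

{\rm(b)} If $H$ is regular, $\Im z_0\ge0$ and $g,g'\in C_c^\infty$, then $\la(H-iP-z)^{-1}g,g'\ra$ stays bounded as $z\to z_0$ with $\Im z>0$.
\end{lemma}

\begin{proof}
(a) The hypothesis excludes eigenvalues near the thresholds. So $P$ has finite rank and Schwartz range, and $(H-z)^{-1}P$ is bounded near the thresholds.

(b) Since $(H-iP-z)^{-1}=(H-z)^{-1}\Pc+(H-i-z)^{-1}P$, only real $z_0$ that are not thresholds need attention. As in \cite{AHS}, choose $\mu\in\R$ such that $z_0$ is not an eigenvalue of $H'=H+\mu P$. The operator $\chi(H')-\chi(H)$ and all commutators of $P$ with $\mathcal A$ have finite rank. Hence $H'$ satisfies the Mourre estimate at $z_0$. By Mourre's theorem \cite{Mo}, $\la\mathcal A\ra^{-1}(H'-z)^{-1}\la\mathcal A\ra^{-1}$ is bounded near $z_0$. It remains to note that $(H-z)^{-1}\Pc g=(H'-z)^{-1}\Pc g$ and $\Pc g\in\cS$.
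\end{proof}

\subsection{Outgoing Gaussians}

\begin{defi}
An \emph{atom} on a Euclidean space $E$ is a function
\[
G(x)=\exp\Big(\tfrac i2(x-x_0)\cdot Z(x-x_0)+i\xi\cdot x\Big),\qquad Z=A+iB,
\]
where $x_0,\xi\in E$ and $A\ge0$, $B>0$ are real symmetric. Let $\Sigma\ge1$ be real symmetric. We say that $G$ has \emph{age} $\Sigma$ if $A+B\ge\Sigma^{-1}$. The Banach space $\fB_\Sigma$ consists of the sums $f=\sum\alpha_jG_j$ of atoms of age $\Sigma$ with $\alpha\in\ell^1$, and
\[
\|f\|_{(\Sigma)}=\inf\sum|\alpha_j| .
\]
If all atoms are allowed, we write $\fB_\infty$ and $\|f\|_{(\infty)}$.
\end{defi}

The norms decrease as $\Sigma$ increases, and they dominate the $L^\infty$ norm. Each atom has age $s$ for all large scalars $s$. The Weyl operators $e^{i(\xi\cdot x+y\cdot p)}$ are isometries of each $\fB_\Sigma$.

By the Gabor expansion \cite{Gro}, every Schwartz function is a sum of Weyl translates of $e^{-|x|^2/2}$, and the $\ell^1$ norm of the coefficients is bounded by a Schwartz seminorm. So $\cS$ is continuously and densely embedded in $\fB_\Sigma$. For an operator that is continuous on $\cS'$, bounds between these spaces need only be checked on atoms.

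A \emph{Schwartz operator} on a Euclidean space $F$ is an operator with kernel in $\cS(F\times F)$. Let $\cV(F)$ be the Fr\'echet space of sums of a Schwartz operator and a multiplication by an element of $\cS(F)$. We put $\cV_c=\cV(X^c)$, and we identify an operator $W$ on $F$ with $W\otimes1$ on $F\oplus Y$.

\begin{lemma}\label{lem:gauss}
Let $E=F\oplus Y$, and let $\Pi$ be the orthogonal projection onto $F$.

{\rm(a)} For $t\ge0$,
\[
\|e^{it\triangle_F/2}f\|_{(\Sigma+t\Pi)}\le2^{\dim F/4}\det(1+t\Pi\Sigma^{-1}\Pi)^{-1/2}\,\|f\|_{(\Sigma)} .
\]

{\rm(b)} If $W\in\cV(F)$, then $\|Wf\|_{(1\oplus\Sigma_Y)}\le C_W\|f\|_{(\Sigma_F\oplus\Sigma_Y)}$. Here $C_W$ is a seminorm of $W$ that does not depend on $Y$, $\Sigma_F$ or $\Sigma_Y$.
\end{lemma}

\begin{proof}
(a) The flow conjugates Weyl operators into Weyl operators, so we may take $G=e^{ix\cdot Zx/2}$. Let $Z_F$ be the compression of $Z$ to $F$. The real part of $e^{-i\pi/4}(1+tZ_F)$ is $(1+t(A+B)_F)/\sqrt2$. For real symmetric $M>0$ and $M'$ one has $|\det(M+iM')|\ge\det M$. Therefore
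\[
|\det(1+t\Pi Z)|=|\det(1+tZ_F)|\ge2^{-\dim F/2}\det(1+t\Pi\Sigma^{-1}\Pi).
\]
Direct substitution shows that
\[
e^{it\triangle_F/2}G=\det(1+t\Pi Z)^{-1/2}e^{ix\cdot Z_tx/2},\qquad Z_t=(Z^{-1}+t\Pi)^{-1}.
\]
Write a nonzero complex vector as $v=u+t\Pi Zu$. Then $Z_tv=Zu$, so that
\[
\la Z_tv,v\ra=\la Zu,u\ra+t|\Pi Zu|^2 .
\]
Hence $Z_t=A_t+iB_t$ with $A_t\ge0$ and $B_t>0$. Moreover,
\[
\la(A_t+B_t)v,v\ra\ge\la\Sigma^{-1}u,u\ra+t|\Pi Zu|^2\ge\la(\Sigma+t\Pi)^{-1}v,v\ra .
\]
The last step is Cauchy--Schwarz applied to $\la v,q\ra=\la u,q\ra+t\la\Pi Zu,\Pi q\ra$ with $q=(\Sigma+t\Pi)^{-1}v$.

(b) Apply the Gabor expansion to the multiplier and to the kernel. This reduces us to two operators: multiplication by $g_0=e^{-|\Pi x|^2/2}$, and the rank one operator $\la\cdot,g_0\ra g_0$ on $F$. Each maps an atom to a Gaussian whose supremum is bounded in terms of $\dim F$. It remains to check the matrix of that Gaussian.

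In the first case it is $\tilde Z=Z+i\Pi$, and $A+B+\Pi\ge1\oplus\Sigma_Y^{-1}$. In the second case it is $i\oplus Z'$, where $Z'$ is the Schur complement of $\tilde Z$ on $Y$. Given a complex vector $y\ne0$ in $Y$, choose $u=(u_F,y)$ with $\Pi\tilde Zu=0$. Then $\la Z'y,y\ra=\la\tilde Zu,u\ra$. The real part of this number is nonnegative, its imaginary part is positive, and their sum is at least $\la\Sigma_Y^{-1}y,y\ra$.
\end{proof}

\subsection{Collisions between clusters}\label{sec:coll}

All operators on $X$ to which we apply the following norms are bounded on each of the spaces $(1+|x|^2+|p|^2)^{j/2}L^2$, $j\in\mathbb Z$. A \emph{family} $T(t)$, $t\ge0$, is required to be strongly continuous on each of these spaces. Families are multiplied by convolution,
\[
(T*T')(t)=\int_0^tT(t-\tau)T'(\tau)\,d\tau ,
\]
and we adjoin a unit $\delta_0$. The Volterra series $(\delta_0-T)^{-1}=\delta_0+\sum_{j\ge1}T^{*j}$ always converges locally uniformly in $t$.

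For scalars $s,s'\ge1$, let $\|T\|_{s\to s'}$ be the supremum of the norms of
\[
T\otimes1:\ \fB_{s\oplus\Sigma}(X\oplus Y)\to\fB_{s'\oplus\Sigma}(X\oplus Y)
\]
over all Euclidean spaces $Y$ and all $\Sigma\ge1$ on $Y$. The space $Y$ accommodates the other particles when $X$ is a subsystem.

We also keep track of commutators with Galilean vector fields, for use in Section~\ref{sec:infty}. Given $t\ge0$, consider
\[
\ell(\tau)=e\cdot x+(e'-\tau e)\cdot p,\qquad|e|\le1,\quad|e'-\tau e|\le1\ \text{ for }0\le\tau\le t,
\]
and put $\operatorname{ad}T=\ell(t)T-T\ell(0)$. Fix an integer $k\ge0$ and define
\[
|T|_{s,t}=\sup_\ell\sum_{j=0}^k\frac1{j!}\,\|\operatorname{ad}^jT\|_{s\to s+t}.
\]
For a matrix of operators we take the largest row sum. The Leibniz rule gives
\begin{equation}\label{eq:submult}
|T_1T_2|_{s,t_1+t_2}\le|T_1|_{s+t_2,t_1}\,|T_2|_{s,t_2}.
\end{equation}
Note that $\operatorname{ad}U_0(t)=0$, and that $\cV_c$ is stable under commutators with $x$ and $p$. Lemma~\ref{lem:gauss} therefore yields, uniformly in $s$ and $t$,
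\begin{equation}\label{eq:basic}
|U_0(t)|_{s,t}\les1,\qquad|W|_{s,0}\les1,\qquad|R|_{s,t}\les1 .
\end{equation}
Here $W$ ranges over a bounded subset of $\cV_c$, and $R$ over a bounded set of Schwartz operators on $X$.

Call a family $T$ \emph{integrable} if $\sup_s|T(t)|_{s,t}$ has a majorant in $L^1(0,\infty)$. Let $[T]$ be the infimum of the integrals of such majorants. Then $[T*T']\le[T][T']$. With $\omega_s(t)=1+t/s$ we introduce two classes of families:
\begin{align*}
T\in\cO_\nu&\quad\text{if}\quad|T(t)|_{s,t}\les\omega_s(t)^{-\nu/2},\\
T\in\cJ_\nu&\quad\text{if}\quad|T(t)|_{s,t}\les\omega_s(t)^{-\nu/2}\big(s^{-3/2}+\la t\ra^{-3/2}\big).
\end{align*}
If $\nu\ge3$, a family in $\cJ_\nu$ has the majorant $C\la t\ra^{-3/2}$. From \eqref{eq:submult} and $\omega_s(t)=\omega_{s+\tau}(t-\tau)\,\omega_s(\tau)$ one obtains
\begin{equation}\label{eq:classes}
\cJ_\nu*\cO_\nu\subset\cO_\nu,\qquad\cJ_\nu*\cJ_\nu\subset\cJ_\nu .
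\end{equation}

The next lemma is the source of all time integrability below. It applies with $\mu=0$, that is, without any decay inside the clusters.

\begin{lemma}\label{lem:inter}
Let $a\ne X$, let $S(t)$ be a family on $X^a$ of class $\cO_\mu$, and put $\nu=\mu+\dim X_a$. Then $S_a(t)=S(t)\otimes e^{it\triangle_a/2}$ belongs to $\cO_\nu$. If $W\in\cV_c$ and $c\not\subset a$, then $S_a(t)W\in\cJ_\nu$.
\end{lemma}

\begin{proof}
We have $\operatorname{ad}S_a=(\operatorname{ad}S)\otimes e^{it\triangle_a/2}$, where on the right $\ell$ is projected to $X^a$. So the commutators are estimated in the same way as the operators themselves.

Start from age $s$ on $X$ and apply $e^{it\triangle_a/2}$ first. This gives a factor $C\omega_s(t)^{-\dim X_a/2}$, with age $s$ on $X^a$ and $s+t$ on $X_a$. Now apply $S(t)$, regarding $X_a$ as part of $Y$. The first claim follows.

For the second claim, $W$ resets the age on $X$ to $\Sigma_1=\Pi^c+s\Pi_c\le s$, and $\Sigma_1^{-1}\ge\frac12(\Pi^c+s^{-1})$. The rank of $\Pi_a\Pi^c\Pi_a$ is $\dim(a+c)-\dim a\ge3$. Hence
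\[
\det(1+t\Pi_a\Sigma_1^{-1}\Pi_a)\gtrsim(1+t)^3\,\omega_s(t)^{\dim X_a-3}.
\]
This improves the previous bound by the factor $(\omega_s(t)/(1+t))^{3/2}\les s^{-3/2}+\la t\ra^{-3/2}$.
\end{proof}

A \emph{collision product} is an operator
\[
\Theta=U_0(t_1)W_1\,U_0(t_2)W_2\cdots U_0(t_r)W_r,\qquad W_i\in\cV_{c_i},\quad t_i\ge0 .
\]
If the $W_i$ lie in fixed bounded sets and $t=\sum t_i$, then $|\Theta|_{s,t}\le C^r$ by \eqref{eq:basic}.

\begin{lemma}\label{lem:repeat}
Fix $r$ and the $W_i$, and let $\eta\le t_i\le L$ for all $i$, where $\eta>0$. The following hold uniformly in the $t_i$.

{\rm(a)} Suppose that $c$ occurs at least twice among the $c_i$, and let $e\in X^c$ be a unit vector. Then $\Theta\,(e\cdot x)$ and $\Theta\,(e\cdot p)$ are finite sums of collision products with the same $t_i$ and $c_i$, and with factors in bounded sets.

{\rm(b)} If the subspaces that occur at least twice span $X$, then $\Theta$ lies in a bounded set of Schwartz operators on $X$.
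\end{lemma}

\begin{proof}
Write $\Theta=U_0(t)W_1(\tau_1)\cdots W_r(\tau_r)$, where $W(\tau)=U_0(-\tau)WU_0(\tau)$ and $\tau_i=t_{i+1}+\dots+t_r$. A linear form in $x$ and $p$ can be moved through this product, and each commutator is a product of the same kind. For $e\in X^{c_i}$,
\[
W_i(\tau_i)\;e\cdot(x+\tau_ip)=W_i'(\tau_i),\qquad W_i'=W_i\,(e\cdot x)\in\cV_{c_i}.
\]
If $c_i=c_j=c$ with $i\ne j$, then $|\tau_i-\tau_j|\ge\eta$. So $e\cdot x$ and $e\cdot p$ are combinations of $e\cdot(x+\tau_ip)$ and $e\cdot(x+\tau_jp)$ with bounded coefficients. This proves (a).

In case (b) every linear form is absorbed in this way, from either side. By iteration, $\Theta$ remains bounded on $L^2$ after multiplication on both sides by arbitrary polynomials in $x$ and $p$.
\end{proof}

We shall use Dyson series as follows. Consider a convolution of finitely many families $e^{-it(H_0+\bW')}\bW''$, where $\bW'$ and $\bW''$ are matrices with entries in $\sum_c\cV_c$. The term of order $r$ in its Dyson series is the integral over $\{t_1+\dots+t_r=t\}$ of at most $C^r$ collision products. Its norm is therefore at most $C^rt^{r-1}/(r-1)!$, with a larger $C$.

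To \emph{truncate} the series is to discard the terms with $r>r_0$, and to insert in the others a continuous cutoff that vanishes if $\min t_i\le\eta$ and equals one if $\min t_i\ge2\eta$. On any fixed interval $[0,L]$, the error has a majorant with arbitrarily small integral, if first $r_0$ is taken large and then $\eta$ small.

\subsection{The matrix Hamiltonian}

A \emph{chain} is a totally ordered subset $\gamma$ of $\cL\setminus\{X\}$ that contains $0$. Let $\Gamma$ be the set of chains, and let $o=\{0\}$. A nonzero $c\in\cL$ acts on $\Gamma$ by
\[
c\gamma=\big(\{0\}\cup\{c+a:a\in\gamma\}\big)\setminus\{X\}.
\]
For a word $w=c_1\cdots c_r$ put $|w|=c_1+\dots+c_r\in\cL$. The empty word has $|w|=0$. Then
\[
w\gamma=c_1(\cdots(c_r\gamma))=\big(\{0,c_1,c_1+c_2,\dots,|w|\}\cup\{|w|+a:a\in\gamma\}\big)\setminus\{X\}.
\]
Define matrices $M_w$ on $\C^\Gamma$ by $(M_w\psi)_\gamma=\psi_{w\gamma}$. They satisfy $M_{w'}M_w=M_{ww'}$ and fix the constant vector $\one$. The formula for $w\gamma$ gives the following rules.
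\begin{itemize}
\item[(W1)] If $|w'|\subset|w|$, then $M_{w'}M_w=M_w$.
\item[(W2)] If $|w|=X$, the range of $M_w$ is $\C\one$. Otherwise $|w|\in w\gamma$ for all $\gamma$.
\item[(W3)] If $|w|\subset\max\gamma$, then $\max w\gamma=\max\gamma$.
\end{itemize}

Let $H$ be admissible. We construct a finite list of pairs $(W,w)$ with $W\in\cV_{|w|}$, by induction on the \emph{level} $|w|$. The pairs of level $b\ne0$ are $(V_b,b)$ and, for each pair $(W,w)$ with $|w|\subsetneq b$, the two \emph{corrections}
\begin{equation}\label{eq:corr}
(-P^bW,\ wb),\qquad(P^bW,\ b).
\end{equation}
Here $P^bW$ is a Schwartz operator on $X^b$. The coefficients of level $b$ add up to $V_b$. Set
\[
\bH=H_0+\sum_{(W,w)}WM_w,\qquad\bP\psi=PM_X\psi=(P\psi_o)\one .
\]
Then $\bH(f\one)=(Hf)\one$. Since $X\gamma=o$ for all $\gamma$, the corrections of level $X$ replace each term $PW\psi_{wo}$ of lower level in $P(\bH\psi)_o$ by $PW\psi_o$. Thus $P(\bH\psi)_o=PH\psi_o$, which means that the projection $\bP$ commutes with $\bH$. Consequently
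\begin{equation}\label{eq:damp}
e^{-it\bH}=e^{-it(\bH-i\bP)}+(1-e^{-t})\,e^{-itH}\bP .
\end{equation}

The central estimate of the paper is the following.

\begin{prop}\label{prop:core}
If $H$ is admissible, then $e^{-it(\bH-i\bP)}\in\cO_n$ for every $k$.
\end{prop}

By \eqref{eq:damp} and \eqref{eq:basic}, this implies $e^{-it\bH}\in\cO_0$. If $P=0$, it says that $e^{-it\bH}\in\cO_n$.

The proof is by induction on $\dim X$ and occupies the rest of this section. In order to cover Theorem~\ref{thm:generic} as well, we assume at first only that the proper subsystems are regular. Let $Q=0$, or let $Q=P$ if $H$ is also regular. Define $\bH_Q$ like $\bH$, with $Q$ in place of $P^X$ in \eqref{eq:corr} and with the additional pair $(-iQ,X)$. Then
\[
\bH_P=\bH-i\bP,\qquad\bH_Q(f\one)=((H-iQ)f)\one .
\]

A pair $(W,w)$ is an \emph{exit} from $\gamma$ if $|w|\not\subset\max\gamma$. Split $\bH_Q=\bH_1+\bW$, where
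\[
(\bW\psi)_\gamma=\sum_{\text{exits from }\gamma}W\psi_{w\gamma}.
\]
By (W3), $\bH_1$ is block diagonal with respect to the sets $\{\gamma:\max\gamma=a\}$, $a\ne X$. The block $a=0$ is $H_0$. For $a\ne0$, deleting $a$ identifies the chains of the block with the chains of the subsystem $X^a$. This identification commutes with the words of level contained in $a$. So the block equals $\bH^a-\frac12\triangle_a$, where $\bH^a$ is the matrix Hamiltonian of $H^a$.

By the induction hypothesis, $e^{-it\bH^a}\in\cO_\mu$ with $\mu=n_a-\dim X_a$. Indeed, this number is $0$ if $P^a\ne0$, and it is the exponent $n$ of the system $H^a$ if $P^a=0$. Lemma~\ref{lem:inter} now gives
\begin{equation}\label{eq:T}
\bU_1(t):=e^{-it\bH_1}\in\cO_n,\qquad T(t):=-i\bU_1(t)\bW\in\cJ_n .
\end{equation}
Restricting a block to constant vectors, we also obtain
\begin{equation}\label{eq:Ua}
U_a\in\cO_{n_a},\qquad U_aI_a\in\cJ_{n_a}\qquad(a\ne X).
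\end{equation}

\subsection{Analysis of $T$}

Call a family \emph{elementary} if it is a finite sum $\sum f_{\alpha\beta}(t)\la\cdot,h_\beta\ra h_\alpha$, where the $h_\alpha$ are Hermite functions and the $f_{\alpha\beta}$ are continuous matrix functions of bounded support.

\begin{lemma}\label{lem:compact}
Let $m=D\cdot\#\cL$. For each $\eps>0$ there is an elementary family $F$ with $[T^{*m}-F]<\eps$.
\end{lemma}

\begin{proof}
A term of the Dyson series of $T^{*m}$ is a collision product built from pairs $(W_i,w_i)$ along a path $\gamma_i=w_i\gamma_{i-1}$. Exactly $m$ of its steps are exits.

Consider a run of consecutive steps, and let $b_i$ be the sum of the levels in the run up to step $i$. If $b_i\ne X$, then $b_i\in\gamma_i$ by (W2). If the next step is an exit, its level is not contained in $\max\gamma_i\supset b_i$, and so $b_{i+1}\supsetneq b_i$. It follows that the levels in a run with $D$ exits span $X$.

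Divide the path into $\#\cL$ such runs. Fewer than $\#\cL$ subspaces occur exactly once as a level in the whole path, so some run contains none of them. Thus Lemma~\ref{lem:repeat}(b) applies to every term.

Since $T^{*m}$ is integrable, we may multiply it by a continuous cutoff to an interval $[0,L]$ and then truncate its Dyson series, at an arbitrarily small cost in $[\,\cdot\,]$. The result takes values in a bounded set of Schwartz operators. On such a set the Hermite expansion of the kernel converges uniformly in $\cS(X\times X)$. The lemma now follows from \eqref{eq:basic}.
\end{proof}

Let $\fB=\fB_\infty(X)^\Gamma$. The operator norm on $\fB$ is bounded by $\sup_s|\cdot|_{s,t}$. For $\Im z\ge0$ and $h\in\cS^\Gamma$ define
\[
\hat T(z)=\int_0^\infty e^{izt}T(t)\,dt,\qquad\bR_1(z)h=i\int_0^\infty e^{izt}\bU_1(t)h\,dt .
\]
By \eqref{eq:T}, $\hat T(z)$ is continuous in the operator norm of $\fB$, the vector $\bR_1(z)h$ is continuous in $\fB$, and
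\begin{equation}\label{eq:R1}
\|\bR_1(z)h\|_{(\infty)}\les s\,\|h\|_{(s)}\qquad(s\ge1).
\end{equation}
Since $\bU_1(t)h\to0$ in $\fB$, we have $\bR_1(z)(\bH_1-z)h=h$. Therefore
\begin{equation}\label{eq:LS}
(1-\hat T(z))h=\bR_1(z)(\bH_Q-z)h,\qquad h\in\cS^\Gamma .
\end{equation}

The semigroup $e^{-it(H-iQ)}$ is contractive on $L^2$. Commuting repeatedly with $p$ and $x-tp$ shows that it grows at most polynomially in each Schwartz seminorm. Hence $(H-iQ-z)^{-1}$ preserves $\cS$ for $\Im z>0$, and \eqref{eq:LS} gives
\begin{equation}\label{eq:LS2}
(1-\hat T(z))(u\one)=\bR_1(z)(g\one),\qquad u=(H-iQ-z)^{-1}g,\quad g\in\cS .
\end{equation}

The next lemma shows that the passage to matrices creates no spurious obstruction, even at real energies.

\begin{lemma}\label{lem:inv}
Let $z_j\to z_0$ with $\Im z_j>0$, and let $\cD$ be dense in $\cS(X)$. Suppose that $\la(H-iQ-z_j)^{-1}g,g'\ra$ is bounded in $j$ for each pair $g,g'\in\cD$. Then $1-\hat T(z_0)$ is invertible on $\fB$.
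\end{lemma}

\begin{proof}
By Lemma~\ref{lem:compact}, $\hat T(z_0)^m$ is compact. So $1-\hat T(z_0)$ is Fredholm of index zero. Let $\Lambda\in\fB^*$ annihilate its range, and define a tempered distribution by $\chi(h)=\Lambda(\bR_1(z_0)h)$. Since $\Lambda(h)=\chi((\bH_1-z_0)h)$, it suffices to show that $\chi=0$. By \eqref{eq:LS},
\begin{equation}\label{eq:chi}
\chi((\bH_Q-z_0)h)=0,\qquad h\in\cS^\Gamma .
\end{equation}

We first show that $\chi$ vanishes on constant vectors. Let $g\in\cD$ and $u_j=(H-iQ-z_j)^{-1}g$. Suppose that $\|u_j\|_{(\infty)}\to\infty$ along a subsequence, and put $v_j=u_j/\|u_j\|_{(\infty)}$. By \eqref{eq:LS2}, $(1-\hat T(z_0))(v_j\one)\to0$. The Fredholm property gives a further subsequence that converges to a function $v$ of norm one. But $\la v,g'\ra=0$ for all $g'\in\cD$ by hypothesis, which is impossible.

Hence $u_j$ is bounded in $\fB_\infty$, and \eqref{eq:LS2} shows that $(1-\hat T(z_0))(u_j\one)\to\bR_1(z_0)(g\one)$. So $\chi(g\one)=0$ for $g\in\cD$, and by continuity for all $g\in\cS$.

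Next we prove that $\chi\circ M_w=0$ for all words $w$, by descending induction on $a=|w|$. For $a=X$ this follows from the above and (W2). Let $a\ne X$. By (W1), and because the coefficients of level $b\subset a$ add up to $V_b$,
\[
\bH_QM_wh=M_wH_ah+\sum_{(W',w'):\ |w'|\not\subset a}M_{ww'}W'h .
\]
The induction hypothesis disposes of the last sum. So \eqref{eq:chi} gives $\chi(M_w(H_a-z_0)h)=0$ for all $h$. Thus $e^{itz_0}\chi(U_a(t)M_wh)$ is independent of $t$. By \eqref{eq:Ua}, and \eqref{eq:R1} with $s=1+t$, it is $O(t^{-1/2})$ as $t\to\infty$. Therefore $\chi(M_wh)=0$. The empty word gives $\chi=0$.
\end{proof}

\subsection{Closing the induction}

From now on $H$ is regular and $Q=P$. By Lemmas \ref{lem:spec}(b) and \ref{lem:inv}, $1-\hat T(z)$ is invertible for all $\Im z\ge0$.

We use the operator valued Paley--Wiener theorem \cite[Section 0]{Pr}. It states the following. Let $S$ be a Bochner integrable function on $(0,\infty)$ with values in the bounded operators on a Banach space, and let $1-\hat S(z)$ be invertible for all $\Im z\ge0$. Then $(\delta_0-S)^{-1}-\delta_0$ is Bochner integrable.

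\begin{lemma}\label{lem:wiener}
The family $(\delta_0-T)^{-1}-\delta_0$ is integrable.
\end{lemma}

\begin{proof}
Write $\mathcal G=(\delta_0-T)^{-1}$. We first work with the operator norm of $\fB$. Since $T$ is only strongly continuous, we regularize it. Let $\varphi_\eta\in C_c^\infty(0,\infty)$ be an approximate identity, and put $T'=(\delta_0-\varphi_\eta)*T$. By Lemma~\ref{lem:compact},
\[
T'^{*m}=(\delta_0-\varphi_\eta)^{*m}*T^{*m}\longrightarrow0\quad\text{in }L^1\text{ as }\eta\to0 .
\]
So for small $\eta$ the family $(\delta_0-T')^{-1}-\delta_0$ has integrable norm. The family $T''=\varphi_\eta*(\delta_0-T')^{-1}*T$ is norm continuous and has integrable norm, and
\[
\delta_0-T=(\delta_0-T')*(\delta_0-T'').
\]
The Paley--Wiener theorem applies to $T''$. Hence the norm of $\mathcal G-\delta_0$ on $\fB$ is integrable.

To pass to the stronger norm $[\,\cdot\,]$, write $T^{*m}=F+E$ with $F$ elementary and $[E]<1$. Let $\mathcal N=(\delta_0-E)^{-1}$ and $q=\delta_0+T+\dots+T^{*(m-1)}$. Both differ from $\delta_0$ by integrable families. We have $\mathcal G=\mathcal N*(q+F*\mathcal G)$ and $\mathcal G=(q+\mathcal G*F)*\mathcal N$. Therefore
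\[
\mathcal G=\mathcal N*q+\mathcal N*F*q*\mathcal N+\mathcal N*(F*\mathcal G*F)*\mathcal N .
\]
By the first part of the proof, $F*\mathcal G*F$ is a finite sum of the operators $\la\cdot,h_\beta\ra h_\alpha$ with $L^1$ coefficients. It is integrable by \eqref{eq:basic}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
The family $\bU(t)=e^{-it\bH_P}$ satisfies $\bU=\bU_1+T*\bU$. Fix $s\ge1$ and put $\mathbf Y(t)=\omega_s(t)^{n/2}\bU(t)$. Then
\[
(\delta_0-T)*\mathbf Y=\omega_s^{n/2}\bU_1+\mathbf E,\qquad
\mathbf E(t)=\int_0^t\big(\omega_{s+\tau}(t-\tau)^{n/2}-1\big)\,T(t-\tau)\mathbf Y(\tau)\,d\tau .
\]
Since $T\in\cJ_n$, we have for $\sigma\ge1$ and $t'\ge0$
\[
\big(\omega_\sigma(t')^{n/2}-1\big)|T(t')|_{\sigma,t'}\les\min(1,t'/\sigma)\big(\sigma^{-3/2}+\la t'\ra^{-3/2}\big)\les\sigma^{-3/2}+\sigma^{-1/4}\la t'\ra^{-5/4}.
\]
By the Dyson series, $|\mathbf Y(t)|_{s,t}\le C_L$ for $t\le L$, uniformly in $s$. In particular $y^*=\sup_{t\le t_0}|\mathbf Y(t)|_{s,t}$ is finite for each $t_0$. Splitting the integral at $\tau=L\ge1$, we find
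\[
|\mathbf E(t)|_{s,t}\les C_L+L^{-1/4}y^*,\qquad t\le t_0 .
\]
Lemma~\ref{lem:wiener} and $\bU_1\in\cO_n$ now give $y^*\le C(1+C_L+L^{-1/4}y^*)$, with $C$ independent of $s$, $t_0$ and $L$. For large $L$ this bounds $y^*$ independently of $s$ and $t_0$.
\end{proof}

Restricting to constant vectors, we conclude that for admissible $H$
\begin{equation}\label{eq:U}
U\in\cO_0,\qquad U\Pc\in\cO_n .
\end{equation}

\section{$L^\infty$ estimates}\label{sec:infty}

In this section $H$ is admissible and $k=D$. For $y\in X$ and a unit vector $e$, let
\[
J_\tau=e\cdot(x-y-\tau p).
\]

\subsection{Short times}

\begin{lemma}\label{lem:short}
For $f\in\cS$ and $0<t\le1$ one has $\|U(t)f\|_{(1)}\les t^{-D/2}\|f\|_{L^1}$. If $f$ is supported in $|x-y|\le1$, then also $\|J_1^jU(1)f\|_{(1)}\les\|f\|_{L^1}$ for $j\le k$, uniformly in $y$ and $e$.
\end{lemma}

\begin{proof}
For $0<\eps\le1$, the convolution kernel of $U_0(t)e^{\eps\triangle/2}$ is $O(t^{-D/2})$ times an atom with $Z=(t+i\eps)/(t^2+\eps^2)$. This atom has age $1$. Letting $\eps\to0$ proves the first claim for $U_0$. The second claim for $U_0$ follows from $J_1^jU_0(1)=U_0(1)J_0^j$.

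The operator $U(t)U_0(-t)$ is a time ordered exponential of the operators
\[
\sum_cU_0(\tau)V_cU_0(-\tau)=\sum_c\int_{X^c}\hat V_c(\xi)\,e^{i\xi\cdot(x-\tau p)}\,d\xi,\qquad0\le\tau\le t ,
\]
with a suitable normalization of $\hat V_c$. This is the cancellation identity of \cite{JSS}. These operators and their iterated commutators with $J_1$ are integrable superpositions of Weyl operators. Hence $U(t)U_0(-t)$ and its first $k$ commutators with $J_1$ are bounded on $\fB_1$.
\end{proof}

Since $U(t)P$ is bounded from $L^1$ to $L^\infty$, this proves Theorem~\ref{thm:main} for $|t|\le1$.

\subsection{The channels}

Suppose that the clusters of $a$ start far apart. Before a time proportional to their distance, they can collide only at a large relative velocity. We use the vector fields $J_\tau$ to show that such collisions are weak.

\begin{prop}\label{prop:channel}
Let $a\ne X$. There is $\delta_1>0$ such that, for all $y$ and all $f\in\cS$ supported in $|x-y|\le1$,
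\[
\|U(\tau)f\|_{(\tau)}\les\tau^{-n_a/2}\|f\|_{L^1},\qquad1\le\tau\le\delta_1\rho_a(y).
\]
\end{prop}

\begin{proof}
Let $\|f\|_{L^1}=1$, $u(\tau)=U(\tau)f$ and $\nu=n_a/2$. Put
\[
N_0(\tau)=\|u(\tau)\|_{(\tau)},\qquad N_1(\tau)=\sup_{|e|=1}\sum_{j=0}^k\tau^{-j}\|J_\tau^ju(\tau)\|_{(\tau)} .
\]
Let $N_i^*$ be the supremum of $\tau^\nu N_i(\tau)$ over $1\le\tau\le\delta_1\rho_a(y)$. Both suprema are finite, and $N_1(1)\les1$ by Lemma~\ref{lem:short}.

\emph{Step 1: $N_1^*\les1+N_0^*$.} For $\lambda\ge1$ put $A_0=J_\tau/(\lambda\tau)$ and $A_1=J_{\lambda\tau}/(\lambda\tau)$. Up to a common additive constant, these are the end values of a vector field $\ell$ that is allowed in $|\cdot|_{\tau,t}$ with $t=(\lambda-1)\tau$. The identity
\[
A_1^jU(t)=\sum_{i=0}^j\binom ji(\operatorname{ad}^iU(t))\,A_0^{j-i}
\]
and $U\in\cO_0$ give $N_1(\lambda\tau)\les\sup_e\sum_{j\le k}\|A_0^ju(\tau)\|_{(\tau)}$.

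The operator $A_0$ generates a group of isometries of $\fB_\tau$. Apply the Landau--Kolmogorov inequality to $\theta\mapsto\Lambda(e^{i\theta A_0}u)$, for $\Lambda\in\fB_\tau^*$. It bounds the terms $0<j<k$ by those with $j=0$ and $j=k$. Thus
\[
N_1(\lambda\tau)\le C\big(N_0(\tau)+\lambda^{-k}N_1(\tau)\big),
\]
with $C$ independent of $\lambda$. Taking $\tau=1$ shows that $N_1\les1$. Since $k>\nu$, we can fix $\lambda$ with $C\lambda^{\nu-k}\le\frac12$, and Step 1 follows.

\emph{Step 2.} Let $T_a=-iU_aI_a$, and iterate $U=U_a+T_a*U$ a total of $\#\cL$ times. By \eqref{eq:Ua} and \eqref{eq:classes},
\[
u(\tau)=v(\tau)+\int_1^\tau S(\tau-\sigma)u(\sigma)\,d\sigma,\qquad S=T_a^{*\#\cL}\in\cJ_{n_a},\quad\|v(\tau)\|_{(\tau)}\les\tau^{-\nu}.
\]
The norm of the integrand in $\fB_\tau$ is at most
\[
C\,(\sigma/\tau)^\nu\big(\sigma^{-3/2}+\la\tau-\sigma\ra^{-3/2}\big)N_0(\sigma).
\]
Let $L\ge1$. The range $\sigma\le L$ contributes at most $C_L\tau^{-\nu}$. The range $L\le\sigma\le\tau-L$ contributes at most $CL^{-1/2}\tau^{-\nu}N_0^*$.

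In the remaining range, $\tau-\sigma\le L$ and $\sigma\ge\tau/2$. Truncate the Dyson series of $S$ on $[0,L]$ so that the error contributes at most $\frac14\tau^{-\nu}N_0^*$. Each collision product $\Theta$ that remains contains $\#\cL$ factors $V_c$ with $c\not\subset a$, so one such $c$ is repeated. For $e=y^c/|y^c|$ we have the operator identity
\[
|y^c|=e\cdot x-\sigma\,e\cdot p-J_\sigma .
\]
Lemma~\ref{lem:repeat}(a) therefore gives
\[
\|\Theta u(\sigma)\|_{(\tau)}\le C_L\,\frac{\sigma}{|y^c|}\,N_1(\sigma)\le C_L\,\delta_1N_1(\sigma).
\]
Altogether,
\[
N_0^*\le C_L+\big(CL^{-1/2}+\tfrac14\big)N_0^*+C_L\,\delta_1N_1^* .
\]
Choose $L$ large and then $\delta_1$ small. By Step 1, $N_0^*\les1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t\ge1$, and let $f\in\cS$ be supported in $|x-y|\le1$. Put
\[
\tau=\max\big(1,\min(t,\delta_1\rho_a(y))\big)\asymp\min\big(t,\la\rho_a(y)\ra\big).
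\]
Write $U(t)\Pc f=U(t-\tau)\Pc\,U(\tau)f$. By \eqref{eq:U} and Proposition~\ref{prop:channel}, or Lemma~\ref{lem:short} if $\tau=1$,
\[
\|U(t)\Pc f\|_{L^\infty}\les(\tau/t)^{n/2}\,\tau^{-n_a/2}\,\|f\|_{L^1}.
\]
The function $\rho_a$ is Lipschitz. A partition of unity on the unit scale therefore gives, for all $f\in C_c^\infty$,
\[
\|U(t)\Pc f\|_{L^\infty}\les t^{-n/2}\int\min\big(t,\la\rho_a(y)\ra\big)^{-(n_a-n)/2}|f(y)|\,dy .
\]
Duality and complex conjugation yield \eqref{eq:main}, and with it the upper bounds in \eqref{eq:sharp}.

For the lower bounds, choose a channel $b\subset a$ with $\dim X_b=n_a$, and an eigenfunction $\psi$ of $H^b$. For $c\not\subset b$, the space $X_b\cap X_c$ is a proper subspace of $X_b$. So there is $v\in X_b$ with $v^c\ne0$ for all $c\not\subset b$.

Let $f=\psi\otimes g$ with $g\in\cS(X_b)$, and let $f_R=f(\cdot-Rv)$. As $R\to\infty$ we have $Pf_R\to0$, and also $I_b(x+Rv)\to0$ and $\rho_a(x+Rv)\to\infty$ for each $x$. By Duhamel's formula,
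\[
\big(1_{\{\rho_a\ge\delta t\}}U(t)\Pc f_R\big)(\cdot+Rv)\longrightarrow U_b(t)f\qquad\text{in }L^2 .
\]
Hence the second norm in \eqref{eq:sharp} is at least
\[
\sup_g\frac{\|U_b(t)f\|_{L^\infty}}{\|f\|_{L^1}}=(2\pi t)^{-n_a/2}\,\frac{\|\psi\|_{L^\infty}}{\|\psi\|_{L^1}} .
\]
Choosing $a$ with $n_a=n$ gives the lower bound for the first norm.
\end{proof}

\subsection{Distorted plane waves}

Let $b$ be a channel and $H^b\psi=E\psi$. The channel wave operators
\[
\Omega^\pm g=\lim_{t\to\pm\infty}e^{itH}e^{-itH_b}(\psi\otimes g),\qquad g\in L^2(X_b),
\]
exist by Cook's method, see \cite{HS}.

\begin{cor}
There are functions $\Phi^\pm\in L^\infty(X\times X_b)$ such that
\[
\Omega^\pm g(x)=\int_{X_b}\Phi^\pm(x,\xi)\,\hat g(\xi)\,d\xi,\qquad g\in\cS(X_b).
\]
For almost every $\xi$ they solve $H\Phi^\pm(\cdot,\xi)=(E+\frac12|\xi|^2)\Phi^\pm(\cdot,\xi)$.
\end{cor}

\begin{proof}
The functions $\psi\otimes e^{i\xi\cdot x_b-\eps|x_b|^2}$ are bounded in $\fB_\infty$, uniformly in $\xi$ and $\eps>0$. Integrating against $\hat g$ and letting $\eps\to0$ gives $\|\psi\otimes g\|_{(\infty)}\les\|\hat g\|_{L^1}$. The flow of $H_b$ multiplies $\hat g$ by a phase, and $U(t)$ is uniformly bounded on $\fB_\infty$ for $t\ge0$ by \eqref{eq:U}. Hence $\|\Omega^-g\|_{L^\infty}\les\|\hat g\|_{L^1}$. The same holds for $\Omega^+$ by conjugation. A bounded operator from $L^1$ to $L^\infty$ has a bounded kernel, and the equation follows from the intertwining property of $\Omega^\pm$.
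\end{proof}

\section{Generic coupling constants}

Thresholds move with the couplings. However, each threshold is independent of at least one coupling, namely that of an interaction joining two of its clusters. We average over that coupling.

\begin{lemma}\label{lem:frac}
Let $H$ be self-adjoint on $L^2(X)$, and let $\phi>0$ be bounded and continuous. For $g\in C_c^\infty$ and $\Im z>0$,
\[
\int_\R\big|\la(H+\zeta\phi-z)^{-1}g,g\ra\big|^{1/2}\frac{d\zeta}{1+\zeta^2}\le\sqrt2\,\pi\,\|\phi^{-1/2}g\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $g\ne0$. For $\Im\zeta\le0$ put $u=(H+\zeta\phi-z)^{-1}g$ and $F(\zeta)=\la u,g\ra$. The function $F$ is bounded and analytic, and
\[
\Im F=\Im z\,\|u\|^2-\Im\zeta\,\|\phi^{1/2}u\|^2>0 .
\]
At $\zeta=-i$ this gives $\|\phi^{1/2}u\|^2\le|F|\le\|\phi^{1/2}u\|\,\|\phi^{-1/2}g\|$. Thus $|F(-i)|\le\|\phi^{-1/2}g\|^2$. The harmonic function $\Re(-iF)^{1/2}$ lies between $|F|^{1/2}/\sqrt2$ and $|F|^{1/2}$. Its Poisson representation at $-i$ proves the lemma.
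\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $\cD=\{g_1,g_2,\dots\}\subset C_c^\infty(X)$ be a countable vector space over $\mathbb Q+i\mathbb Q$ that is dense in $\cS$. Choose $\beta_l>0$ such that $\sum_l\beta_l\|\phi_c^{-1/2}g_l\|<\infty$ for all $c\in\mathcal C$. Define the Borel function
\[
\Psi(\kappa,\lambda)=\liminf_{j\to\infty}\sum_l\beta_l\,\big|\la(H(\kappa)-\lambda-i/j)^{-1}g_l,g_l\ra\big|^{1/2}.
\]
Fix $\lambda\in\R$, an element $c\in\mathcal C$, and all couplings other than $\kappa_c$. By Lemma~\ref{lem:frac} and Fatou's lemma, $\Psi(\kappa,\lambda)<\infty$ for almost every $\kappa_c$.

For $a\ne X$, let $\mathcal Z_a$ be the set of those $\kappa$ for which $\Psi(\kappa,\lambda)=\infty$ at some eigenvalue $\lambda$ of $H^a(\kappa)$. The number $\lambda$ is such an eigenvalue if and only if
\[
\lim_{j\to\infty}j^{-1}\big|\la(H^a(\kappa)-\lambda-i/j)^{-1}h,h\ra\big|>0
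\]
for some $h$ in a fixed orthonormal basis. So $\mathcal Z_a$ is the projection of a Borel set, and is therefore Lebesgue measurable.

Choose $c\in\mathcal C$ with $c\not\subset a$. Along a line in the direction of $\kappa_c$, the operator $H^a(\kappa)$ is constant and has countably many eigenvalues. Hence each such line meets $\mathcal Z_a$ in a null set. By Fubini's theorem, $\mathcal Z_a$ is null.

By induction on $\dim X$, all proper subsystems of $H(\kappa)$ are regular for almost every $\kappa$. Fix such a $\kappa$ outside $\bigcup_a\mathcal Z_a$, and let $\lambda$ be a threshold. Then $\Psi(\kappa,\lambda)<\infty$. By polarization, the hypothesis of Lemma~\ref{lem:inv} holds with $Q=0$ along a subsequence of $\lambda+i/j$.

Thus $1-\hat T(\lambda)$ is invertible, and $(1-\hat T(z))^{-1}$ is uniformly bounded for $z$ near $\lambda$ with $\Im z\ge0$. By \eqref{eq:LS2}, for each $g\in\cS$ the function $(H(\kappa)-z)^{-1}g$ is bounded in $L^\infty$ for such $z$ with $\Im z>0$. The lower half plane follows by conjugation. By Lemma~\ref{lem:spec}(a), $H(\kappa)$ is regular, and therefore admissible.
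\end{proof}

\end{document}
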